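\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\USp}{\mathrm{USp}}
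\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\epsilon}

\title[Products of Dwork hypersurfaces and Sato--Tate]{Products of Dwork hypersurfaces and the Sato--Tate conjecture for the mirror quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Sato--Tate conjecture, with group $\USp(4)$, for all but finitely many members of the mirror quintic family over any totally real field. The result extends to pure, regular, symplectic compatible systems of rank four with Zariski dense image, and holds jointly for any number of independent such systems and elliptic curves. We also prove that the zeta function of any product of Dwork quintics and elliptic curves has meromorphic continuation.
\end{abstract}
\maketitle

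\section{Introduction}
In \cite{hsbt}, Harris, Shepherd-Barron and Taylor use the Dwork families of hypersurfaces to attack the Sato--Tate conjecture for elliptic curves. Barnet-Lamb \cite{bl} turns their method on the quintic member of these families,
$$Y_t:\quad X_1^5+X_2^5+X_3^5+X_4^5+X_5^5=5tX_1X_2X_3X_4X_5,$$
and continues its whole zeta function for $t\in\Q-\Z[1/10]$. He cuts $H^3(Y_t)$ into pieces, each with distinct Hodge--Tate numbers. The largest piece, $V_t$, has rank four and is the motive of the mirror quintic. His paper closes by explaining that the method stops as soon as a Hodge--Tate number is repeated.

That obstacle blocks the two questions one most wants to ask next. Does $V_t$ itself satisfy the Sato--Tate conjecture? (See \cite{fks} for the formulation and numerical evidence.) And can one continue the zeta function of a product $Y_{t_1}\times\dots\times Y_{t_k}$? Both concern tensor constructions whose Hodge numbers are unbounded. The same difficulty arises for elliptic curves. As far as I know, equidistribution has been proved for at most two curves at once \cite{harris}.

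In this paper I answer both questions, over any totally real field $F$.
\begin{itemize}
\item Any tensor product of irreducible regular systems, as defined in section 2, is potentially automorphic (Theorem \ref{tensor}). Hence any product of Dwork quintics and elliptic curves has a meromorphic zeta function (Corollary \ref{zeta}).
\item Regular symplectic systems of ranks two and four satisfy the Sato--Tate conjecture jointly, in any number, when their joint monodromy is as large as possible (Theorem \ref{st}). This covers $V_t$ for all but finitely many $t\in F$. It also covers any finite set of geometrically non-isogenous elliptic curves without complex multiplication (Corollary \ref{stcor}).
\end{itemize}

No lifting theorem in irregular weight is used. Instead, section 3 proves a converse theorem for $\GL_n$ in which one twists only by self-dual cohomological cusp forms $\tau$ of one large rank and one weight. Section 4 uses the Dwork families to find a field over which a given regular system $\cR$ has automorphic tensor product with every such $\tau$. For any cusp form $\sigma$, the $L$ function of $\sigma\otimes\cR\otimes\tau$ is then a Rankin--Selberg $L$ function, so $\sigma\otimes\cR$ is automorphic, and we can iterate. The forms so produced have no known Galois representations, so a separate argument is needed to exclude unexpected poles. This is given in section 5.

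Several ideas are borrowed. Venkatesh \cite{ven} first proved a converse theorem with the Kuznetsov formula, and this was extended in \cite{bfl,blomer}. Those papers twist by characters and use the trace formula of $\GL_2$ or $\GL_3$ itself, whereas I use that of a much larger orthogonal group. Converse theorems and highly ramified twists gave the tensor products $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$ \cite{ram,ks}. The test function in section 3 is a variant of Howe's vectors. The idea of linking one factor of a regular tensor product to an induced representation by congruences appears in \cite{adp}, and the way I make the link is that of \cite{hsbt,blggt}.

\section{Dwork families and the pieces of their cohomology}
Throughout, $F$ is totally real and $\eps$ is the cyclotomic character. By a \emph{regular system} we mean a weakly compatible system $\cR=\{\rho_\lambda\}$ of representations of $G_F$ \cite[\S5.1]{blggt} which is pure of some weight $w$, has distinct Hodge--Tate numbers, and preserves perfect pairings into $\eps^{-w}$ of sign $(-1)^w$. We call it \emph{irreducible} if $\rho_\lambda$ is absolutely irreducible for all $\lambda$ above a set of primes of density one. We fix a complex embedding of the coefficients. When comparing with automorphic forms we scale Frobenius eigenvalues to have absolute value one.

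\begin{lemma}\label{dec}
A regular system of rank at most six is a direct sum of irreducible regular systems.
\end{lemma}
\begin{proof}
By \cite[Theorem 2.1]{pt} it is a direct sum of systems, self-dual with the same multiplier, which become cuspidal automorphic over a finite extension. By regularity the pairing is perfect on each summand. Polarized cuspidal systems of rank at most six are irreducible at almost all $\lambda$ \cite{hui}.
\end{proof}

For $n$ even, consider the hypersurface $\sum_{i=0}^nX_i^{n+1}=(n+1)t\prod X_i$, where $t^{n+1}\ne1$. Let $V^{(n)}_t$ be the part of its middle cohomology fixed by the diagonal symmetries, so that $V_t=V^{(4)}_t$. We need three facts, the first two from \cite[\S1]{hsbt}.
\begin{itemize}
\item[(D1)] $V^{(n)}_t$ is a regular system of rank $n$ with Hodge--Tate numbers $0,\dots,n-1$. The geometric monodromy of the family is Zariski dense in $\Sp_n$.
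\item[(D2)] Suppose the prime factors of $M$ are large in terms of $n$. Let $\bar\rho:G_K\to\GSp_n(\Z/M\Z)$ have multiplier $\eps^{1-n}$. Then the pairs consisting of $t$ and a symplectic isomorphism $V_t^{(n)}[M]\cong\bar\rho$ form a smooth, geometrically connected curve over $K$.
\item[(D3)] If $l\equiv1\bmod n+1$ and $t$ reduces to $0$ at a place above $l$, then the $l$-adic member of $V^{(n)}_t$ is crystalline and ordinary there.
\end{itemize}
For (D3), the automorphisms of the Fermat hypersurface split the fibre at $0$ into characters of $G_{\Q_l}$. The slopes of Frobenius depend only on the reduction, so the Newton and Hodge polygons at $t$ agree.

Now return to the quintic, and put $K=F(\zeta_5)$ and $K^+=F(\sqrt5)$. Over $K$, the cohomology $H^3(Y_t)$ is the sum of eigenspaces $H_{v,t}$ for the diagonal symmetries. Here $v$ runs over the vectors in $(\Z/5\Z)^5$ of sum zero, modulo $(1,\dots,1)$, and $H_{0,t}=V_t$. The group $\Gal(K/F)\subset(\Z/5\Z)^\times$ permutes the eigenspaces by scaling $v$.

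\begin{proposition}\label{pieces}
For $t\in F$ with $t\neq1$, each nonzero $H_{v,t}$ is the restriction of a regular system over $K^+$ of rank at most four.
\end{proposition}
\begin{proof}
Let $v\ne0$. By \cite[\S3]{bl}, which rests on \cite{katz}, a nonzero $H_{v,t}$ has rank two and Hodge--Tate numbers $1,2$. Up to permutation and scaling, $v$ is represented by $(0,0,0,1,4)$ or $(2,2,3,3,0)$. So some involution $s$ of the coordinates takes $v$ to $-v$. Let $g\in G_{K^+}-G_K$ act on $H_{v,t}$ by $s\circ g$. This extends the action of $G_K$, since $s$ is defined over $\Q$. The pairing $x\cup sy$ is perfect and alternating, with multiplier $\eps^{-3}$. Compatibility follows from the Lefschetz formula, because the rest of the cohomology of $Y_t$ is Tate.
\end{proof}

\section{A converse theorem}
A \emph{weight} is a sequence $\mu_1>\dots>\mu_m>0$ in $\frac12+\Z$. It is \emph{$\kappa$-spaced} if $\mu_m$ and all the gaps are at least $\kappa$. Suppose given a weight $\mu$, a rational prime $q$, a finite place $v_1\nmid q$, and an irreducible symplectic representation $\vartheta$ of $W_{F_{v_1}}$ of dimension $2m$. We write $\cT$ for the set of self-dual cuspidal representations $\tau$ of $\GL_{2m}(\A)$ which
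\begin{itemize}
\item have parameter $\bigoplus_i\Ind_{\C^\times}^{W_\R}(z/\bar z)^{\mu_i}$ at every real place,
\item have parameter $\vartheta$ at $v_1$, and
\item are unramified at the finite places not dividing $qv_1$.
\end{itemize}

\begin{theorem}\label{converse}
Let $n\ge3$. Let $m$ be large in terms of $n$, and $\kappa$ large in terms of $n$ and $m$. Then the following holds for every totally real field $F$.

Let $(\phi_v)$ be a collection of $n$-dimensional local Langlands parameters, almost all unramified. Suppose the Frobenius eigenvalues occurring in the $L$ factors of $\phi_v$ and $\phi_v^\vee$ have absolute value at most $\Nm v$. Choose $\cT$ with $\mu$ $\kappa$-spaced, $q>2m+2$, and both $F/\Q$ and $\phi$ unramified at $v_1$ and above $q$.

Suppose that for every $\tau\in\cT$, and every Dirichlet character $\chi$ of $q$-power order and conductor, the completed $L$ function of $\phi\otimes\tau\otimes\chi$ is entire, is bounded in vertical strips, and satisfies the standard functional equation. Then some isobaric automorphic representation of $\GL_n(\A)$ has parameter $\phi_v$ at almost every $v$.
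\end{theorem}

It will be essential that $m$ and $\kappa$ do not depend on $F$. The plan is to average the functional equations over forms $\tau$ ramified at $q$ to a large depth $T$. One side of the average is the Fourier series which we hope is automorphic. On the other side the root number leaves a single Bruhat cell, and that cell is visibly an automorphic function on $\GL_n$, of small level. We then let $T\to\infty$.

\begin{proof}
We write $B$ for constants depending only on $n$, and $C$ for constants depending only on $n$ and $m$. Their values may change from line to line. Implied constants may depend on all the data of the theorem, but not on $T$. Two further exponents $L$ and $A$ will be fixed in step 5, in terms of $n$ alone. They do not affect $B$. A quantity is \emph{negligible} if it is $O(T^{-A})$.

For an invertible matrix $g$, let $\|g\|_v$ be the largest absolute value of an entry of $g$ or $g^{-1}$. At real places we use an equivalent smooth function which is at least $1$. Put $\|g\|=\prod_v\|g\|_v$. The number of rational matrices with $\|g\|\le X$ is $O(X^c)$, where $c$ depends only on the size of the matrices. We write $[N]$ for $N(F)\backslash N(\A)$.

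Let $G$ be the split group $\SO_{2m+1}$, with standard basis $e_1,\dots,e_{2m+1}$ and upper unipotent subgroup $N$. Extend the standard additive character to $N(\A)$ by $\psi(u)=\psi(\sum_{i\le m}u_{i,i+1})$. Let $K_v$ be the standard hyperspecial subgroup. At places dividing the different we conjugate it by a diagonal element so that $\psi$ becomes unramified.

The stabilizer of $\langle e_1,\dots,e_n\rangle$ is $(H\times G_0)U$, with $H=\GL_n$ and $G_0=\SO_{2(m-n)+1}$. Put $N_H=N\cap H$, $N_0=N\cap G_0$ and $N'=UN_0$. The stabilizer of $\psi|_{N'}$ in $H$ is the group $P$ of matrices with last row $(0,\dots,0,1)$. Define
$$\mm(g)=(\langle ge_j,e_i\rangle)_{i,j\le n},\qquad c_r(g)=\det(\langle ge_j,e_i\rangle)_{i,j\le r}\quad(r\le m).$$
Then $\mm$ is $N'$-bi-invariant and $c_r$ is $N$-bi-invariant. For $h,h'\in H$,
$$\mm(h^{-1}gh')={}^th\,\mm(g)\,h',\qquad c_r(h^{-1}gh')=\det(hh')\,c_r(g)\quad(r\ge n).$$
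We use the following familiar fact, for both $G$ and $G_0$.
\begin{itemize}
\item[$(*)$] In $\iint_{[N]^2}\sum_\gamma f(u\gamma u')\psi(uu')\,du\,du'$, the double cosets on which all the $c_r$ vanish contribute nothing, except for $N(F)$ itself.
\end{itemize}
Indeed, a double coset contributes only if $\psi(uu')$ is trivial on its stabilizer. Its Weyl element is then $w_0w_M$, the product of the long elements of $G$ and of a standard Levi subgroup $M$. If the $r$th simple root is not in $M$, then $c_r\ne0$ on that cell. If $M=G$, the torus part of $\gamma$ fixes $\psi$ and so is trivial.

\emph{Step 1: the test function at $q$.} Put $\cO=\cO_F\otimes\Z_q$ and $a=m+1$. Let $k$ be large and put $T=\#(\cO/q^{2k})$. Choose $\chi$ with $\chi_q(1+u)=\psi(q^{-2k}au)$ for $u\in q^k\cO$.

Let $Q(X)=X\prod_{i=1}^m(X^2-i^2)$. Give $\cO[X]/(Q)$ the perfect symmetric pairing
$$\langle p_1,p_2\rangle=\sum_{Q(x)=0}\mathrm{Res}_{X=x}\frac{p_1(X)p_2(-X)}{Q(X)}.$$
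After scaling it by a unit, we can complete the vectors $e_i=(X-a)^{i-1}$, $i\le m+1$, to a standard basis. Multiplication by $X$ is then an element $\Xi$ of the Lie algebra of $G$ over $\cO$. It vanishes below the subdiagonal, and $\Xi e_i=e_{i+1}+ae_i$ for $i\le m$. Its eigenvalues $0,\pm1,\dots,\pm m$ are distinct modulo $q$.

On the principal congruence subgroup $K(q^k)\subset G(\cO)$ we have the character $\theta_0(g)=\psi(\frac12q^{-2k}\mathrm{tr}\,\Xi(g-1))$. Let $d$ be the diagonal element on which all simple roots take the value $q^{-2k}$. Put
$$J=dK(q^k)d^{-1},\qquad\theta(g)=\theta_0(d^{-1}gd),\qquad g_0=d\Big(\frac{a-\Xi}{a+\Xi}\Big)^nd^{-1}.$$
Let $f_q$ be $\theta^{-1}$ extended by zero, and let $f'_q(g)=f_q(gg_0^{-1})$. We need three properties.

(i) The character $\theta$ equals $\psi$ on $N\cap J$. It equals $\chi\circ\det$ on the lower triangular elements of $H\cap J$. Hence for $h\in P(F_q)$ the integral $\int_Nf_q(h^{-1}u)\psi(u)\,du$ vanishes unless $h=u_1b$, with $u_1\in N_H$ and $b\in P\cap J$ lower triangular. In that case it is $\mathrm{vol}(N\cap J)\psi(u_1)\chi(\det h)$.

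(ii) On $J$ and on $Jg_0$, conjugation by $d$ shows that the entries of $\mm(g)$ lie in $q^{2km}\cO$, and that $|c_r(g)|_q\le T^{-r(2m+1-r)}$. \emph{On $Jg_0$ equality holds for $r=n$.} To see this we must check that the pairing
$$\sum_{Q(x)=0}\mathrm{Res}_{X=x}\frac{(a-X)^np_1(X)p_2(X)}{(a+X)^nQ(X)}$$
is perfect on polynomials of degree less than $n$. There is no residue at infinity, so the sum is minus the residue at $-a$. In the basis $(X+a)^i$ its matrix is antitriangular, with units on the antidiagonal.

(iii) Let $\pi$ be an irreducible generic representation of $G(F_q)$ with a nonzero $(J,\theta)$-eigenspace. Then $g_0$ acts on that space by a scalar $\varepsilon_\pi$, and
\begin{equation}\label{gamma}
\gamma(s,\phi_q\otimes\pi\otimes\chi,\psi)=c\,\varepsilon_\pi T^{2mn(1/2-s)},
\end{equation}
where $c\ll T^C$ is independent of $\pi$ and $s$.

To prove this, conjugate by $d$ and work at one place above $q$. The centralizer of $\Xi$ is a split torus whose integral points normalize $\theta_0$. Take an eigenvector for these points, with character $\eta=(\eta_1,\dots,\eta_m)$. Then $\eta_i(1+u)=\psi(q^{-2k}iu)$ for $u\in q^k\cO$, so $\eta$ has conductor $q^{2k}$ on every coroot. Our vector therefore spans the type which Roche attaches to $\eta$. By \cite[Theorem 7.7]{roche}, $\pi$ is a subquotient of a principal series induced from an extension of $\eta$. So its $\gamma$ factor is a product of abelian ones.

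If $\xi$ has conductor $q^{2k}$ and $\xi(1+u)=\psi(xu)$ on $q^k\cO$, then $\gamma(\frac12,\xi,\psi)=\xi(x)^{-1}\psi(x)$. Apply this to the unramified twists of $\chi\eta_i^{\pm1}$. The part of the product which depends on $\pi$ is $\prod_i\eta_i\big(\frac{a-i}{a+i}\big)^n$, and this is the eigenvalue of $g_0$.

\emph{Step 2: averaging the functional equation.} Let $S$ consist of $v_1$ and the places above $q\infty$. We complete $f_q$ to $f=\prod f_v$, and $f_q'$ to $f'$ with the same factors. For $v\notin S$ take the characteristic function of $K_v$.

At $v_1$ take the conjugate of a matrix coefficient of the generic supercuspidal representation with parameter $\vartheta$ \cite{js}, or a sum of such. The $P$-module $C_c^\infty(N_H\backslash P,\psi)$ is irreducible. So we can arrange that $h\mapsto\int_Nf_{v_1}(h^{-1}u)\psi(u)\,du$ restricts on $P$ to the \emph{standard function}. By this we mean the function supported on $N_HP(\cO_v)$ and equal to $\psi(u)$ on $uP(\cO_v)$.

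At a real place take the conjugate of a $K$-finite matrix coefficient of the generic discrete series of weight $\mu$, with $\int_Nf_v\psi\ne0$ \cite[\S2]{lm}. Given $R$, we have $f_v(g)\ll\|g\|_v^{-R}$ once $\kappa$ is large in terms of $m$ and $R$ \cite{mil}. We take $R$ large in terms of $A$ and $C$. This is the only condition on $\kappa$.

For $h,y\in H(\A)$ put
$$I_f(h,y)=\int_{[N']}\int_{[N]}\sum_{\gamma\in G(F)}f(h^{-1}u\gamma u'y)\,\psi(uu')\,du'\,du.$$
Below, $y$ runs over the elements which are trivial at $S$ and have $y_v=\diag(\varpi_v^{\nu_1},\dots,\varpi_v^{\nu_n})$ elsewhere, with $\nu$ a partition depending on $v$. Write $\Nm y=|\det y|^{-1}$.

The spectral expansion of $I_f$ is a finite sum over generic cuspidal representations $\pi$ of $G(\A)$. Each transfers, compatibly at all places, to some $\tau\in\cT$ \cite{ckpss,js}. By the Casselman--Shalika formula, the term of $\pi$ depends on $y$ through the factor $\delta_G^{1/2}(y)\mathrm{sp}_y(\tau)$. Here $\delta_G$ is the modulus character of the Borel subgroup, and $\mathrm{sp}_y(\tau)$ is the product of the characters of $\Sp_{2m}(\C)$ of highest weights $\nu$ at the Satake parameters. These values are real. The term of $\pi$ in $I_{f'}$ is $\varepsilon_\pi$ times its term in $I_f$.

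Let $A_v$ be the Frobenius eigenvalues in the $L$ factor of $\phi_v$, padded with zeros to length $n$. Put $a(y)=\chi(\det y)\prod_vs_\nu(A_v)$, with $s_\nu$ the Schur polynomial. Littlewood's identity for symplectic characters gives
$$L^S(s,\phi\otimes\tau\otimes\chi)=\sum_\fd\frac{b(\fd)}{\Nm\fd^{2s}}\sum_y\frac{a(y)\,\mathrm{sp}_y(\tau)}{\Nm y^s},$$
where $b$ gives the coefficients of the Euler product of $\chi^2\wedge^2A_v$. In particular $b$ does not depend on $\tau$.

Call a place outside $S$ \emph{good} if $\phi$ and $F/\Q$ are unramified there. Fix a good place $v_2$. Let $\Sigma$ consist of $v_2$ and at most one other good place. Choose a scalar $z\in H(F_\Sigma)$ with $|z|_v\asymp T^{-2L}$ for $v\in\Sigma$, and put $Z=|\det z|^{-1}$.

Let $\omega_0$ be a smooth cutoff equal to $1$ below $ZT^2$ and to $0$ above $2ZT^2$. Let $\rho$ be one equal to $0$ below $ZT^{-2}/2$ and to $1$ above $ZT^{-2}$. With $b^*$ the Dirichlet inverse of $b$, put
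$$\omega(x)=\rho(x)\sum_\fd b^*(\fd)\,\omega_0(x\Nm\fd^2),\qquad\omega_1(x)=\sum_\fd b(\fd)\,\omega(x\Nm\fd^2).$$
Then $\omega_1=\omega_0$ on $[ZT^{-2},\infty)$, and $\omega_1\ll T^C$ on $[1,\infty)$. Integrate $L^S$ against the Mellin transform of $\omega$, move the contour to the left, and apply the functional equation. The $\gamma$ factors at $v_1$ and infinity are the same for all $\tau$, and so are the $\eps$ factors outside $S$. By (\ref{gamma}) we obtain
$$\sum_ya(y)\,\omega_1(\Nm y)\,\mathrm{sp}_y(\tau)=\varepsilon_\pi\sum_ya'(y)\,\mathrm{sp}_y(\tau).$$
Here $a'(y)$ is independent of $\tau$, and $a'(y)\ll_j(T\Nm y)^C\big(T^{2mn+2}/(Z\Nm y)\big)^j$ for all large $j$. Summing over the spectrum gives
\begin{equation}\label{main}
\sum_ya(y)\,\omega_1(\Nm y)\,\delta_G^{-1/2}(y)\,I_f(zh,y)=\sum_ya'(y)\,\delta_G^{-1/2}(y)\,I_{f'}(zh,y).
\end{equation}
Put $\cX_\Sigma=H(F_\Sigma)\times P(\A^\Sigma)$. We evaluate (\ref{main}) on
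$$\cX_\Sigma(T)=\{h\in\cX_\Sigma:\ \|h\|\le T^L,\ T^{-1}\le|\det h|\le T\}.$$

The count of rational matrices gives $I_{f'}(zh,y)\ll(T\Nm y)^C$. So the terms on the right with $\Nm y>T^{2mn+3}/Z$ are negligible. By the same count, and the choice of $R$, the values of $f$ and $f'$ at elements $g$ with $\|g\|_\infty>T$ make a negligible contribution, even in absolute value. For the remaining $g$, (ii) gives the idelic bound
\begin{equation}\label{minor}
|c_r(g)|\ll T^{-r(2m-r)}.
\end{equation}

\emph{Step 3: the left side.} Suppose $g=(zh)^{-1}u\gamma u'y$ contributes, with $\|g\|_\infty\le T$ and with $u,u'$ in fixed compact sets. We have $\|zh\|\,\|y\|\ll T^{BL}$. By (ii) and (\ref{minor}), each entry of $\mm(\gamma)$ and each $c_r(\gamma)$ with $r>n$ has idelic absolute value $\ll T^{BL-m}$. For $m$ large they all vanish, by the product formula. So up to a negligible error we may restrict $\gamma$ to the set $\Omega$ where they vanish. This set is stable under $H(F)N(F)$ on both sides.

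The restricted sum is left $P(F)$-invariant in $h$. Its constant terms along the standard parabolic subgroups of $H$ vanish. Indeed, each contains an integral of the cuspidal function $f_{v_1}$ over the unipotent radical of a parabolic subgroup of $G$. The sum therefore has the usual Whittaker expansion over $N_H(F)\backslash P(F)$. By $(*)$ it equals
$$\sum_{\delta\in N_H(F)\backslash P(F)}\int_{N(\A)}f((\delta zh)^{-1}uy)\,\psi(u)\,du.$$

Define $W=\prod W_v$ on $\cX_\Sigma$ as follows. For $v\notin S$, let $W_v$ be the spherical Whittaker function with $W_v(y_v)=\delta_H^{1/2}(y_v)s_\nu(A_v)$. At $v_1$ and above $q$, let it be the standard function. At real places put $W_v(h)=|\det h|^{n/2-m}\int_Nf_v(h^{-1}u)\psi(u)\,du$. Set
$$\Theta(h)=\sum_{\delta\in N_H(F)\backslash P(F)}W(\delta h).$$
\emph{This function does not depend on $T$.}

To check convergence, let $t$ be the torus part of $\delta h$ in the Iwasawa decomposition. If $W(\delta h)\ne0$, then $t$ is dominant at the finite places, and its last entry is controlled by $h$. The product formula for $\det\delta$ then gives $\|t\|\ll(\|h\|\,\|t\|_\infty)^C$. There are $O((X\|h\|)^C)$ cosets $\delta$ with $\|t\|\le X$, and $W(\delta h)\ll\|h\|^C\|t\|_\infty^{C-R}$. So the series converges absolutely, and on $\cX_\Sigma(T)$ the terms with $\|t\|_\infty>T^{1/n}$ remain negligible after multiplication by $T^C$.

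The function $\Theta$ is nonzero on $P(\A)$, since $W(1)\ne0$. At each $v\in\Sigma$ it is a spherical Hecke eigenfunction with parameter $A_v$.

Now sum over $y$ on the left of (\ref{main}). At each $v\notin S$ the integral selects the $y_v$ equal to the torus part of $\delta zh$. This has the required form when it is dominant, since the last row of $zh$ is integral. The local result is $\chi(\det)|\det|^{m-n/2}W_v$ at $\delta zh$. We have $\Nm y=Z|\det h|^{-1}|\det t|_\infty$, so $\omega_1(\Nm y)=1$ when $\|t\|_\infty\le T^{1/n}$.

Divide (\ref{main}) by $\chi(\det h)|\det h|^{m-n/2}$, and average it over right translation by $P(\cO)$. By (i), this turns the factor at $q$ into a positive multiple of the standard function. After multiplication by a constant which is $O(T^C)$, the left side becomes $\Theta(h)+O(T^{-A})$.

\emph{Step 4: the right side.} I claim that these operations turn the right side into $\Phi_T(h)+O(T^{-A})$, for a function $\Phi_T$ on $H(F)\backslash H(\A)$ with two properties.
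\begin{itemize}
\item[(a)] It is a sum of functions, each right invariant under a principal congruence subgroup $K(\fc)$, with $\fc$ prime to $\Sigma$ and $\Nm\fc\ll T^B$.
\item[(b)] Its right derivatives of order at most $j$ at each real place are $O_j(T^{C+Bj})$.
\end{itemize}

Cut $f'$ off smoothly at $\|g\|_\infty\ll T$, and insert a smooth cutoff to $T^{-1}\ll|\det h|\ll T$. As $\Nm y\le T^{2mn+3}/Z$, we have
\begin{equation}\label{det}
|\det(zhy)|\gg T^{-2mn-4}.
\end{equation}
For $m$ large and $n<r\le m$ we have $r(2m-r)>2mn+4$. So (\ref{minor}) and the product formula force $c_r(\gamma)=0$. On the other hand $c_n(\gamma)\neq0$, by (ii).

Let $w\in G(F)$ exchange $e_1,\dots,e_n$ with the dual basis vectors and act by $(-1)^n$ on their orthogonal complement. Since $c_n(\gamma)\ne0$, we can write uniquely $\gamma=u_1w\delta\gamma_0u_2$, with $u_i\in U(F)$, $\delta\in H(F)$ and $\gamma_0\in G_0(F)$. Then $c_{n+j}(\gamma)=\pm\det\delta\cdot c_j(\gamma_0)$. By $(*)$ for $G_0$, only $\gamma_0\in N_0(F)$ contributes. Unfolding gives
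\begin{equation}\label{cell}
I_{f'}(zh,y)=|\det(zhy)|^{2m-n}\int_{[N_H]}\sum_{\delta\in H(F)}k\big({}^t(zh)\,\delta uy\big)\,\psi(u)\,du,
\end{equation}
where
$$k(x)=\int_{N'(\A)}\int_{U(\A)}f'(uwxu')\,\psi\big(zh\,u\,(zh)^{-1}\big)\,\psi(yu'y^{-1})\,du'\,du.$$

We first bound the region of integration. Put $g=uwxu'$, so that $\mm(g)=x$. For $v\nmid q$ put $D_v=\|g\|_v^n/|\det x|_v$. By (\ref{det}) and the equality in (ii),
$$\prod_{v\nmid q}D_v\ll T^{\,n+(2mn+4)-n(2m+1-n)}=T^{n^2+4}.$$
The point is that $m$ has cancelled. Write $u=u_1u_0$ with $u_1\in U$ and $u_0\in N_0$. The vectors $u_1we_i$ are obtained from the vectors $ge_j$ ($i,j\le n$) by multiplying by $x^{-1}$. So the entries of $u_1$ are $O(D_v)$ at $v$, with constant $1$ at almost all $v$. The same holds for $u'$. At $q$, the same argument shows that $d^{-1}u_1d$ and $d^{-1}u'd$ are integral. It follows that $u$ and $u'$ range over a region of volume $O(T^C)$, and that $\|x\|\ll T^C$.

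Next, $k$ does not depend on $h\in\cX_\Sigma(T)$. Outside $\Sigma$ this is because $P$ fixes $\psi$. At $v\in\Sigma$ the entries of $zh$ are $O(T^{-L})$. So for $L>n^2+4$ the character $\psi_v(zh\,u_1(zh)^{-1})$ is trivial on the region of integration.

We may therefore define $k$ using the character $\psi(u_0)\prod_{v\notin\Sigma}\psi_v(u_1)$. The right side of (\ref{cell}) then makes sense for all $h\in H(\A)$, and it is left $H(F)$-invariant. Summing over $y$ and normalizing as in step 3 defines $\Phi_T$.

Replacing $h$ by $hh_1$ has three effects on the integrand of $k$. It translates $f'$ on the left by $h_1$, conjugates the character of $u_1$ by $h_1$, and introduces a power of $|\det h_1|$. So each derivative at a real place $v$ costs $O(D_v)$. This gives (b).

For (a), split $k$ according to the ideal generated by $\det x$ away from $q$. At $v\in\Sigma$ each piece is spherical. At any other finite $v\nmid q$ it has level of norm $O(D_v)$, with constant $1$ at almost all $v$. At $q$, the character involves only the entries $(i,n+1)$ of $u_1$, which lie in $q^{-2kn}\cO$. Also $f'_q$ is left invariant under those $h_1$ congruent to $1$ modulo $q^{2kn}$. So the level at $q$ divides $q^{2kn}$. This proves (a).

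\emph{Step 5: comparing different depths.} Let $\Psi$ be the difference of the functions $\Phi_T$ belonging to $k$ and $k+1$. It satisfies (a) and (b), and it is $O(T^{-A})$ on $\cX_\Sigma(T)$. I claim that
\begin{equation}\label{cauchy}
\Psi(h)\ll T^{B-A}\qquad\text{for all }h\in H(\A)\text{ with }\|h\|\le T^{1/2n}.
\end{equation}

After multiplying $h$ by a rational diagonal matrix, write $h=x_0p$ with $x_0\in\SL_n(\A)$ and $p=\diag(p_1,1,\dots,1)$. We can arrange that the finite part of $p_1$ lies in a fixed compact set and is a unit at $v_2$, and that $\|x_0\|,\|p\|\ll T^B$. On $\SL_n(F)\backslash\SL_n(\A)$, with its probability measure, put $E(x)=\rho(x)\Psi(xp)$. Here $0\le\rho\le1$ is a smooth cutoff with bounded derivatives. It is spherical at all finite places, equals $1$ at $x_0$, and is supported on points with a representative of norm $O(T^B)$. Then $E$ again satisfies (a) and (b), with level prime to $v_2$. Decompose it orthogonally according to exact level, $E=\sum E_\fc$, where $\Nm\fc\ll T^B$.

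Let $\cD=\prod_{v|\infty}(1-\sum_iX_{v,i}^2)$, where the $X_{v,i}$ form a basis of $\mathfrak{sl}_n(F_v)$. For a function $E'$ of level $\fc$, Sobolev's inequality at each real place gives
\begin{equation}\label{sob}
|E'(x)|\ll(\Nm\fc\,\|x\|)^B\,\|\cD^{n^2}E'\|_2.
\end{equation}
Put $M=\|E\|_2+T^{-A}$. By the spectral theorem and (b),
$$\|\cD^iE\|_2\le\|E\|_2^{1-i/j}\|\cD^jE\|_2^{i/j}\ll MT^{Bi+(A+C)i/j}.$$
Taking $j$ large removes the dependence on $A$ and $C$. By (\ref{sob}) and elliptic regularity, each $E_\fc$ is $O(T^BM)$ everywhere. So are its derivatives of order at most $2n^2$ at each real place.

Let $\mathsf T$ be the averaging Hecke operator of $\SL_n(F_{v_2})$ attached to $\diag(\varpi^i,1,\dots,1,\varpi^{-i})$, where $\Nm v_2^{\,i}\asymp T^{L/2}$. By strong approximation, the only $\SL_n(F_{v_2})$-invariant functions are the constants. As $n\geq3$, the operator $\mathsf T$ has norm $O(T^{-L/4})$ on their orthogonal complement \cite{oh}. Apply (\ref{sob}) at $x=1$ to $\mathsf T(E_\fc\bar E_{\fc'})-\int E_\fc\bar E_{\fc'}$, and sum over $\fc$ and $\fc'$. We get
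$$(\mathsf T|E|^2)(1)=\|E\|_2^2+O(T^{B-L/4}M^2).$$
We now fix $L>4B$. The left side only involves values of $\Psi$ on $\cX_\Sigma(T)$, so it is $O(T^{-2A})$. Hence $M\ll T^{-A}$, and (\ref{cauchy}) follows. We fix $A=B+1$.

\emph{Step 6: the limit.} By (\ref{cauchy}) the $\Phi_T$ converge locally uniformly to a continuous function $\Phi$ on $H(F)\backslash H(\A)$. By (b) and (\ref{cauchy}) it has moderate growth. It equals $\Theta$ on $\cX_\Sigma$, so it is nonzero. By strong approximation $H(F)\cX_{\{v_2\}}$ is dense. Thus $\Phi$ does not depend on $\Sigma$, and it is a spherical eigenfunction with parameter $A_v$ at \emph{every} good place. Convolving at the other places, we may take it to be smooth, $K$-finite and of uniform moderate growth.

Some constant term of $\Phi$, along a parabolic subgroup with Levi factor $\prod_{i=1}^r\GL_{n_i}$, pairs nontrivially with a cuspidal representation $\bigotimes\sigma_i$ \cite[I.3.4]{mw}. The pairing is a nonzero continuous function $\varphi$ of the $r$ variables $\log|\det|$. Let $\mathsf t_{i,v}$ be translation by $\log\Nm v$ in the $i$th variable, with the appropriate sign. The Hecke equations at good places read
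$$\prod_i\det(X-\sigma_{i,v}\mathsf t_{i,v})\,\varphi=\det(X-A_v)\,\varphi.$$
Substitute $X=\alpha\mathsf t_{i,v}$, with $\alpha$ a Satake parameter of $\sigma_{i,v}$. We see that $\varphi$ is killed by a nonzero polynomial in $\mathsf t_{i,v}$.

Using two places of different residue characteristics, we find that the translates of $\varphi$ by a dense subgroup of $\R^r$ span a finite-dimensional space. That space is stable under all translations, so it contains an exponential. The exponential satisfies the same equations. So there are $s_i\in\C$ such that $\boxplus_i\sigma_i|\det|^{s_i}$ has parameter $A_v$ at every good place.
\end{proof}

\section{Controlling the $L$ functions of tensor products}
We must now supply the twists. For $\tau\in\cT$ write $r(\tau)$ for the associated regular system.

We use the following form of \cite[Theorem 4.2.1]{blggt}. Let $\rho$ and $\rho'$ be $l$-adic members of regular systems of rank $n$, and of the same weight, over a totally real field $K$, with $l\ge2(n+1)$. Suppose both are potentially diagonalizable above $l$. Suppose their reductions are isomorphic and irreducible on $G_{K(\zeta_l)}$. If $\rho'$ is cuspidal automorphic, then so is $\rho$.

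Potential diagonalizability is preserved by restriction and by tensor products. It holds for ordinary crystalline representations. It also holds for crystalline representations of an unramified field in the Fontaine--Laffaille range \cite[Lemma 1.4.3]{blggt}.

Given a Galois extension $F'/F$, call an intermediate field $F''$ \emph{admissible} if $F'/F''$ is soluble.

\begin{proposition}\label{link}
Let $\cR_1,\dots,\cR_k$ be irreducible regular systems over $F$. Let $\mu$ be a weight which is sufficiently spaced in terms of their ranks and Hodge--Tate numbers. Then there is a finite totally real Galois extension $F'/F$ such that the following hold over every admissible $F''$.
\begin{enumerate}
\item Each $\cR_i$ is cuspidal automorphic.
\item If $v_1$ and $q$ avoid a certain finite set of primes, there is a $\vartheta$ such that $\cR_i\otimes r(\tau)$ is cuspidal automorphic for every $i$ and every $\tau\in\cT$.
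\end{enumerate}
\end{proposition}
The family $\cT$ here is the one over $F''$, so the field has to be chosen before $\tau$.

\begin{proof}
\emph{Step 1: reduction to odd weight.} Suppose $\cR=\cR_i$ has even weight. Choose a CM quadratic extension $E/F$ over which it stays irreducible. Choose an algebraic character $\xi$ of $G_E$ with $\xi\xi^c=\eps^{-u}$ and Hodge--Tate numbers $0$ and $u$, where $u$ is large and odd. Then $\cR\otimes\Ind\,\xi$ is an irreducible regular system of odd weight. By \cite[Lemmas 2.2.2 and 2.2.4]{blggt}, the assertions for it imply those for $\cR$. After a Tate twist, we may therefore assume that $\cR$ has even rank $n$ and weight $n-1$.

\emph{Step 2: choice of primes.} Take a cyclic CM field $E_0/\Q$ of degree $n$, linearly disjoint from $F$. Take an algebraic character $\xi_0$ of $G_{E_0}$ with $\xi_0\xi_0^c=\eps^{1-n}$ and Hodge--Tate numbers $0,\dots,n-1$. Its induction restricts to an irreducible regular system $\cR_0$ over $F$, of rank $n$ and weight $n-1$.

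Choose distinct primes $l,l'\equiv1\bmod n+1$ which split in the coefficient fields. Take them large in terms of $F$, $\cR$, $\cR_0$, $m$ and $\mu$. Let $\rho$ be an $l$-adic member of $\cR$, and $\rho_0$ an $l'$-adic member of $\cR_0$. By \cite[Proposition 5.3.2]{blggt} we can arrange that $\bar\rho$ is irreducible over $F(\zeta_l)$ and that $\bar\rho_0$ is irreducible over $F(\zeta_{l'})$. Together they give a representation into $\GSp_n(\Z/ll'\Z)$ with multiplier $\eps^{1-n}$. Let $F_0$ be the compositum of $E_0$ with the field this representation cuts out.

\emph{Step 3: a point on the Dwork family.} Choose a soluble totally real Galois extension $F_1/F$, linearly disjoint from $F_0$, such that $\bar\rho$, $\bar\rho_0$ and $V_0^{(n)}[ll']$ are locally trivial at every place of $F_1$ above $ll'$. The curve (D2) for $\bar\rho\times\bar\rho_0$ over $F_1$ has a point above $t=0$ at each of these places. It also has one at each real place, because involutions of multiplier $-1$ form a single $\Sp_n(\Z/ll'\Z)$-conjugacy class.

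Apply Moret-Bailly's theorem \cite[Proposition 3.1.1]{blggt} to the Weil restriction of this curve to $F$. We obtain a totally real Galois extension $F'/F$, linearly disjoint from $F_0F_1$, in which the places above $ll'$ split. We also obtain $t\in K=F'F_1$, reducing to $0$ at all places above $ll'$, such that
$$V^{(n)}_t[l]\cong\bar\rho|_{G_K},\qquad V^{(n)}_t[l']\cong\bar\rho_0|_{G_K}.$$
To treat all the $\cR_i$ together, choose $F_1$ to trivialize all the residual representations at all the chosen primes, and use the product of the curves.

\emph{Step 4: adding $\tau$.} Let $F''$ be admissible and take $q\ne l,l'$. Take $v_1\nmid2mll'$ unramified in $F_0K$. Let $\vartheta$ be induced from a character of conductor two of a totally ramified extension of $F''_{v_1}$ of degree $2m$. Choose the character to restrict, on the subfield of index two, to the quadratic character of class field theory. Then $\vartheta$ is symplectic. Wild inertia acts through $2m$ distinct characters, which inertia permutes transitively. So $\vartheta$ is irreducible on inertia, even modulo $l$ or $l'$.

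Now let $\tau\in\cT$. Since $\bar\rho$ is unramified at $v_1$, every inertia-stable subspace of $\bar\rho\otimes\bar r_l(\tau)$ has the form $X\otimes\bar r_l(\tau)$. Hence $\bar\rho\otimes\bar r_l(\tau)$ is irreducible over $K(\zeta_l)$. The same argument applies to $\bar\rho_0\otimes\bar r_{l'}(\tau)$.

The field $F''$ is unramified above $ll'$. So $r_l(\tau)$ and $r_{l'}(\tau)$ are Fontaine--Laffaille, and therefore potentially diagonalizable. (This is why we kept the ramification in $F_1$.) So are $\rho$ and $\rho_0$, and by (D3) the $l$-adic and $l'$-adic members of $V^{(n)}_t$ are potentially diagonalizable too. The spacing of $\mu$ makes all our tensor products regular.

Over $K$, the representation $\rho_0\otimes r_{l'}(\tau)$ is cuspidal automorphic, by soluble base change and cyclic automorphic induction \cite{ac}. Lifting at $l'$ shows that $V_t^{(n)}\otimes r(\tau)$ is automorphic. Lifting at $l$ then shows that $\rho\otimes r_l(\tau)$ is automorphic. Finally $K/F''$ is soluble, so this descends to $F''$ \cite[Lemma 2.2.2]{blggt}. Omitting $\tau$ from the argument proves (1).
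\end{proof}

Say that $\cR$ is \emph{$N$-good} over a field if two conditions hold. First, it is cuspidal automorphic. Second, for every unitary cuspidal $\sigma$ of rank at most $N$, some isobaric representation has the Satake parameters of $\sigma\otimes\cR$ at almost all places. If $\sigma$ is tempered almost everywhere, the cuspidal constituents of this isobaric representation are unitary and tempered almost everywhere.

\begin{theorem}\label{tensor}
Let $\cR_1,\dots,\cR_k$ be irreducible regular systems over $F$, and let $N\ge1$. There is a finite totally real Galois extension $F'/F$ such that every $\cR_i$ is $N$-good over every admissible field. Consequently $\cR_1\otimes\dots\otimes\cR_k$ is potentially automorphic, and its partial $L$ function has meromorphic continuation to $\C$.
\end{theorem}
\begin{proof}
Choose $m$ and $\mu$ suitable for Proposition \ref{link}, and for Theorem \ref{converse} in all ranks up to $N\max_i\mathrm{rank}\,\cR_i$. This choice does not depend on a field. Let $F'$ be given by Proposition \ref{link}, and work over an admissible field. Let $\pi$ correspond to $\cR_i$, and let $\sigma$ be unitary cuspidal of rank at most $N$. We may assume both ranks are at least two.

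Let $\phi_v$ be the tensor product of the parameters of $\sigma_v$ and $\pi_v$. The Jacquet--Shalika bounds give the required bound on eigenvalues. Choose $v_1$ and $q$ away from all ramification. For $\tau\in\cT$, let $\Pi$ be the cuspidal representation attached to $\cR_i\otimes r(\tau)$.

At every place, the parameter of $\Pi$ is the tensor product of those of $\pi$ and $\tau$. At finite places this is local-global compatibility \cite[Theorem 2.1.1]{blggt}. At real places the two parameters agree on $\C^\times$ and contain no trivial character of $\C^\times$, so they agree.

The $L$ function of $\phi\otimes\tau\otimes\chi$ is thus the Rankin--Selberg $L$ function of $\sigma\chi$ and $\Pi$. We may assume $2m>N$, so the ranks differ. This function is then entire and bounded in strips, and it has the standard functional equation. Theorem \ref{converse} applies.

For $N$ large, induction on $k$ shows that $\bigotimes\cR_i$ is automorphic over every admissible field. By Brauer's theorem, its partial $L$ function over $F$ is a product of integer powers of automorphic $L$ functions over these fields.
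\end{proof}

\begin{corollary}\label{zeta}
Let $t_1,\dots,t_k\in F-\{1\}$, and let $E_1,\dots,E_j$ be elliptic curves over $F$. The zeta function of $Y_{t_1}\times\dots\times Y_{t_k}\times E_1\times\dots\times E_j$ has meromorphic continuation to $\C$.
\end{corollary}
\begin{proof}
By the K\"unneth formula we need only treat tensor products of some of the $H^3(Y_{t_i})$ and $H^1(E_i)$. Decompose each $H^3$ into its eigenspaces. The term in which every label $v$ is zero is a tensor product of regular systems over $F$.

The other terms are permuted freely by $\Gal(K/F)$, where $K=F(\zeta_5)$. So their sum is induced from $K$. By Proposition \ref{pieces}, each is the restriction of a tensor product $X$ of regular systems over $K^+$. Its $L$ function over $K$ is $L(s,X)L(s,X\otimes\eta)$, where $\eta$ is the character of $K/K^+$. Now apply Lemma \ref{dec} and Theorem \ref{tensor}.
\end{proof}

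\section{Controlling the poles}
For equidistribution we need to know that each irreducible representation of $\Sp_4$ yields a \emph{cuspidal} form. We deduce this from a rigidity property of modules over the representation ring of $\Sp_4$.

Let $\Z[\Lambda]=\Z[x^{\pm1},y^{\pm1}]$ be the character ring of a maximal torus $\TT$ of $\USp(4)$. We write $e^\nu$ for its monomials and $\CT$ for the constant term. We give it the inner product $\CT(g\bar g')$. Let $\fW$ be the Weyl group, of order $8$. Put $\Tr\,g=\sum_{w\in\fW}g^w$ and $s_\nu=\Tr\,e^\nu$. The representation ring is $R=\Z[\Lambda]^\fW=\Z[\alpha,\beta]$, where
$$\alpha=x+x^{-1}+y+y^{-1},\qquad\beta=1+(x+x^{-1})(y+y^{-1}).$$

\begin{lemma}\label{rigid}
Let $M$ be an $R$-module which is free over $\Z$ on an orthonormal basis containing an element $o$. Suppose that:
\begin{enumerate}
\item $\alpha$ and $\beta$ act by symmetric matrices with nonnegative entries, and $\|gr\|\le\sup_\TT|g|\cdot\|r\|$ for all $g\in R$ and $r\in M$;
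\item every basis element occurs in some $\alpha^i\beta^jo$;
\item $\alpha o$ and $\beta o$ are basis elements different from $o$;
\item $M$ and $M/Ro$ are torsion-free over $R$.
\end{enumerate}
Then $\langle go,o\rangle=\int_{\USp(4)}g$ for every $g\in R$.
\end{lemma}
\begin{proof}
Join two basis elements when the corresponding entry of $\alpha+\beta$ is nonzero. This gives a connected graph of bounded degree. We will show that far from $o$ it looks like the lattice $\Lambda$.

\emph{Step 1: finiteness.} For $r,r'\in M$, the integers $\langle s_\nu r,r'\rangle$ are by (1) the Fourier coefficients of a measure on $\TT$, of mass at most $8\|r\|\|r'\|$. By Cohen's idempotent theorem \cite[Chapter 3]{rudin}, such a measure is a finite combination of characters times Haar measures of closed subgroups.

So given $r$, there is a nonzero $g\in R$ which vanishes on the singular part of the measure of $(r,r)$. By the Riemann--Lebesgue lemma, $gs_\nu r\to0$ weakly as $\nu\to\infty$. Any weak limit of the $s_\nu r$ is an integer vector of finite norm, so it lies in $M$. It is killed by $g$, so it is zero by (4). Thus $\langle s_\nu r,r'\rangle=0$ for all but finitely many $\nu$.

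Cohen \cite{cohen} also showed that the $L^1$ norm of an integer trigonometric polynomial tends to infinity with its number of terms. So for basis elements $b$ and $c$, the number of $\nu$ with $\langle s_\nu b,c\rangle\ne0$ is bounded by an absolute constant.

Put $p=\sum_\nu\langle s_\nu o,o\rangle e^{-\nu}\in R$, so that $\CT(pg)=8\langle go,o\rangle$ for $g\in R$. By Weyl's integration formula we must show that $p=|\Delta|^2$, where
$$\Delta=(1-x^2)(1-y^2)(1-xy)(1-x/y).$$

\emph{Step 2: clusters at infinity.} Call a sequence $\lambda_i\in\Lambda$ \emph{generic} if $\lambda_i-w\lambda_i\to\infty$ for all $w\ne1$. For such a sequence, for fixed $g,g'\in\Z[\Lambda]$ and $r\in M$, and for $i$ large, step 1 gives
\begin{equation}\label{toep}
\langle\Tr(ge^{\lambda_i})r,\ \Tr(g'e^{\lambda_i})o\rangle=\langle\Tr(g\bar g')r,o\rangle.
\end{equation}

Both $x$ and $y$ are roots of $X^4-\alpha X^3+(\beta+1)X^2-\alpha X+1$. So the set $\cG=\{x^ay^b:0\le a,b\le3\}$ generates $\Z[\Lambda]$ over $R$. The union of the supports of the vectors $\Tr(ge^{\lambda_i})o$, for $g\in\cG$, has bounded size. Along a subsequence it splits into $J$ clusters of bounded diameter whose mutual distances tend to infinity. \emph{Choose the sequence so that $J$ is as large as possible.}

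Along a further subsequence, the graph seen from the $j$th cluster converges to a connected graph $\cC_j$. The group $\Z\cC_j$ is an $R$-module. It satisfies (1) and the uniform bound of step 1. The parts of $\Tr(ge^{\lambda_i})o$ near the clusters define nonzero $R$-linear maps $\iota_j:\Z[\Lambda]\to\Z\cC_j$, with
\begin{equation}\label{split}
\sum_j\langle\iota_jg,\iota_jg'\rangle=\CT(pg\bar g').
\end{equation}

We may assume each $\iota_j$ is injective. Indeed, the $j$th form in (\ref{split}) is given by a nonzero positive contraction of $L^2(\TT,p)$ which commutes with $R$. Such an operator is $\sum_{w\in\fW}a_w\cdot w$, with bounded functions $a_w$, and $a_1\ge0$ is not almost everywhere zero. Replace $\lambda_i$ by $\lambda_i+\nu_i$, where $\nu_i$ is generic and grows very slowly. Each old cluster gives at least one new cluster, hence exactly one, by maximality. By the Riemann--Lebesgue lemma the new $j$th form is $\int a_1pg\bar g'$. This is positive definite on $\Z[\Lambda]$.

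\emph{Step 3: each $\cC=\cC_j$ is a copy of $\Lambda$.} Put $|\nu|=|\nu_1|+|\nu_2|$. The $s_\nu$ with $|\nu|\le k$ have the same rational span $R_k$ as the $\alpha^a\beta^b$ with $a+2b\le k$. The quartic equation above shows that $e^\nu\in\sum_{g\in\cG}R_{|\nu|+6}\,g$.

Fix $b\in\cC$, and consider the supports of the $s_\nu b$ with $\nu$ dominant and $|\nu|\le k$. By positivity and connectedness, their union contains the support of every $\iota_je^\nu$ with $|\nu|\le k-O(1)$. Since $\iota_j$ is injective, the union has at least $2k^2-O(k)$ elements.

On the other hand there are only $k^2/4+O(k)$ such dominant $\nu$. For fixed $c\in\cC$ and $\lambda\in\Lambda$, the uniform bound of step 1 shows that all but $O(k)$ of them satisfy
\begin{equation}\label{gen}
\langle s_\nu b,s_{\nu+\lambda}c\rangle=\langle s_\lambda b,c\rangle.
\end{equation}
In particular all but $O(k)$ have $\|s_\nu b\|^2=8$, and the rest have $\|s_\nu b\|^2\le64$. So the count is tight. For all but $O(k)$ of these $\nu$, the vector $s_\nu b$ has exactly eight nonzero entries, each $\pm1$, and its support meets none of the other supports. The signs are all $+$, because $\sum_{a+2b\le k}\alpha^a\beta^b$ has nonnegative matrix entries and involves $s_\nu$ with positive coefficient. By (\ref{gen}), every $s_\lambda$ therefore acts on $\Z\cC$ by a nonnegative matrix.

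Now take a large ball about some $c_0\in\cC$, and a much larger box about $0$ in $\Lambda$. Choose $\nu$ such that $s_{\nu+\lambda}c$ has the properties just described, for all $c$ in the ball and $\lambda$ in the box. Pick $b$ in the support of $s_\nu c_0$, and put
$$\ell(c)=\sum_{\lambda\text{ in the box}}\langle s_{\nu+\lambda}c,b\rangle e^{-\lambda}.$$
Then $\ell(c_0)=1$, and each $\ell(c)$ is zero or a monomial. Inside the ball, $\ell$ commutes with $\alpha$ and $\beta$. If $\ell(c)\neq0$, it follows that $\ell$ is nonzero at each neighbour of $c$.

Letting the ball grow and passing to a subsequence, we obtain an $R$-linear map $\ell:\Z\cC\to\Z[\Lambda]$ taking vertices to monomials. If $c'\ne c$, then $c'$ occurs in some $s_\lambda c$ with $\lambda\ne0$. So $\ell(c')$ occurs in $s_\lambda\ell(c)$, and it differs from $\ell(c)$. Thus $\ell$ identifies $\Z\cC$ isometrically with $\Z[\Lambda]$.

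\emph{Step 4: there is only one cluster.} The map $\iota_j$ is now an $R$-linear endomorphism of $\Z[\Lambda]$. So it has the form $g\mapsto\sum_wa_wg^w$, with rational functions $a_w$. If two of these were nonzero, the support of $\iota_je^{\nu_i}$ would have unbounded diameter for generic $\nu_i$. That would contradict the maximality of $J$. After changing $\ell$ by an element of $\fW$, we thus have $\iota_jg=D_jg$ with $0\ne D_j\in\Z[\Lambda]$. By (\ref{split}), $p=\sum_j|D_j|^2$. By (3),
$$\sum_j\|\alpha D_j\|^2=\sum_j\|\beta D_j\|^2=8.$$

The Newton polygon of $\alpha D_j$ has at least four vertices, and exactly four only if all edges of the polygon of $D_j$ are diagonal. The same holds for $\beta D_j$, with edges parallel to the axes. If both polygons have four vertices, then $D_j$ has a single term and $\|\beta D_j\|^2\ge5$. In every case $\|\alpha D_j\|^2+\|\beta D_j\|^2\ge9$. Hence $J=1$ and $p=|D|^2$.

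\emph{Step 5: identifying $D$.} For $r\in M$, let $\iota(r)\in\Z\cC=\Z[\Lambda]$ be the limit of the part of $s_{\lambda_i}r$ near the cluster, along a diagonal subsequence. This map is $R$-linear and bounded. By (\ref{toep}),
$$\CT\big(\iota(r)\overline{Dg}\big)=\langle r,\Tr(g)o\rangle\qquad(g\in\Z[\Lambda]).$$
For each $g$, the functional $r\mapsto\CT(\iota(r)\bar g)$ is bounded and integer-valued. So it is $\langle r,r_g\rangle$ for some $r_g\in M$. The last display gives $p\,r_g=\Tr(\bar Dg)o$. By (4) we have $r_g\in Ro$, so $\Tr(g/D)\in R$ for all $g$.

Thus $1/D$ lies in the inverse different of $\C[\Lambda]$ over $\C[\Lambda]^\fW$. In codimension one this extension ramifies exactly along the fixed loci of the reflections, with index two. So the different is $(\Delta)$, and $D$ divides $\Delta$.

Since $|D|^2$ is $\fW$-invariant, $D$ is an integer times a monomial times a product of some of
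$$d_1=(1-x)(1-y),\qquad d_2=(1+x)(1+y),\qquad d_3=(1-xy)(1-x/y).$$
Each of $d_1,d_2,d_3,d_1d_2$ has squared norm $4$. As $\|D\|^2=8$, only $d_1d_3$, $d_2d_3$ and $\Delta$ remain, up to units. The first is the Weyl denominator of $\SO(5)$, and gives $\langle\alpha o,o\rangle=-1$. The second gives $+1$. By (3), $D$ is a unit times $\Delta$.
\end{proof}

Let $\cR$ be a regular system of odd weight and rank four, with Zariski dense image in $\GSp_4$. Let $\cR'$ be the rank five summand of $\wedge^2\cR$. It is a regular system. By Lemma \ref{dec}, both $\cR$ and $\cR'$ are irreducible.

\begin{proposition}\label{cusp}
Let $\xi$ be an irreducible representation of $\Sp_4$. There is an $N$ such that $\xi(\cR)$ is cuspidal automorphic over every finite totally real extension of $F$ over which $\cR$ and $\cR'$ are $N$-good.
\end{proposition}
\begin{proof}
Over such a field, take the free abelian group on the unitary cuspidal representations, of all ranks, which are tempered almost everywhere. Let $o$ be the trivial character. On representations of rank at most $N$, let $\alpha$ and $\beta$ act by tensoring with $\cR$ and $\cR'$. By strong multiplicity one they commute wherever this makes sense.

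By Rankin--Selberg theory, $\langle r,r'\rangle$ is the Dirichlet average over $v$ of $\mathrm{tr}\,r_v\cdot\overline{\mathrm{tr}\,r'_v}$. This gives (1) of Lemma \ref{rigid}, wherever it makes sense. Condition (3) holds because $\cR$ and $\cR'$ are cuspidal.

For (4), let $x_v^{\pm1},y_v^{\pm1}$ be the Frobenius eigenvalues of $\cR$. The Satake parameters of any constituent of $\alpha^i\beta^jo$ are monomials of bounded degree in these. By Chebotarev's theorem and Zariski density, monomials of bounded degree take distinct values at a set of $v$ of density one. At such a $v$, a combination $r$ of these constituents defines an element $[r]_v\in\Z[\Lambda]$, and $[gr]_v=g[r]_v$.

If $gr=0$ with $g\ne0$, then $[r]_v=0$ for all these $v$, so $\langle r,r\rangle=0$. If $gr=g'o$, then $g'/g=[r]_v$ lies in $\Z[\Lambda]$, hence in $R$. It follows that $r=(g'/g)o$.

Suppose now that $\|\xi o\|\ne1$ over a sequence of fields with $N\to\infty$. The graphs have bounded degree and bounded entries. So along a subsequence the balls about $o$ of each radius stabilize. The limit satisfies all the hypotheses of Lemma \ref{rigid}, which gives $\|\xi o\|^2=\int\xi^2=1$. This is a contradiction. So for $N$ large, $\pm\xi o$ is a single cuspidal representation. Comparing ranks, the sign is $+$.
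\end{proof}

\begin{theorem}\label{st}
Let $\cR_1,\dots,\cR_k$ be regular systems over $F$ of odd weights and ranks $n_i\in\{2,4\}$. Suppose that for some $\lambda$ the Zariski closure of their joint image contains $\prod\Sp_{n_i}$. Then their normalized Frobenius classes are equidistributed in $\prod\USp(n_i)$ for Haar measure.
\end{theorem}
\begin{proof}
By \cite[Appendix to Chapter I]{serre}, it suffices to show that the partial $L$ function of each nontrivial irreducible $\xi=\bigotimes\xi_i$ is holomorphic and nonzero on $\mathrm{Re}\,s\ge1$. Say $\xi_k$ is nontrivial.

If $n_k=2$, then $\xi_k(\cR_k)$ is itself an irreducible regular system. Indeed, the monodromy group of $\cR_k$ is connected at one $\lambda$, hence at all $\lambda$. So it contains $\SL_2$ whenever it is irreducible.

Apply Theorem \ref{tensor}, with $N$ large, to the $\cR_i$, to the rank five systems $\cR_i'$, and to $\xi_k(\cR_k)$ if $n_k=2$. By Brauer's theorem we may replace $F$ by an admissible field, at the cost of twisting by a character $\chi$ of finite order. Then $\xi_k(\cR_k)$ is a cuspidal representation $\pi$, by Proposition \ref{cusp} when $n_k=4$.

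The representation $\chi\otimes\bigotimes_{i<k}\xi_i(\cR_i)$ is an integer combination of unitary cuspidal representations $\sigma$. The Satake parameters of each $\sigma\chi^{-1}$ are monomials of bounded degree in the eigenvalues of $\cR_1,\dots,\cR_{k-1}$. By the theorems of Jacquet--Shalika and Shahidi, $L(s,\sigma\times\pi)$ is holomorphic and nonzero on $\mathrm{Re}\,s\ge1$ unless $\pi\cong\sigma^\vee|\det|^{it}$ for some real $t$. In that case the ratio of two distinct weights of $\xi_k$ would agree, at almost every Frobenius, with one of finitely many such monomials. This contradicts Chebotarev's theorem and the hypothesis on the joint image.
\end{proof}

\begin{corollary}\label{stcor}
\begin{enumerate}
\item For all but finitely many $t\in F$, the Frobenius classes of $V_t$ are equidistributed in $\USp(4)$.
\item Let $E_1,\dots,E_k$ be elliptic curves over $F$ without complex multiplication, no two of them isogenous over $\bar F$. Their Frobenius classes are equidistributed in $\mathrm{SU}(2)^k$.
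\end{enumerate}
\end{corollary}
\begin{proof}
For a local system on a curve whose geometric monodromy has perfect Lie algebra, the Galois image at all but finitely many $F$-points is open in the full monodromy group \cite{ct}. With (D1), this gives the hypothesis of Theorem \ref{st} in case (1). In case (2) the hypothesis follows from Serre's open image theorem, Faltings' isogeny theorem and Goursat's lemma.
\end{proof}

\section{Concluding remarks}
The argument applies to anything built from regular systems by tensor products, however large the Hodge numbers become. It may help to say where it stops.

\subsection{Dwork hypersurfaces of larger degree} Theorem \ref{tensor} applies to all tensor powers of $V_t^{(n)}$ whenever this system is irreducible. For $n\ge6$ this does not give the Sato--Tate conjecture. The other fundamental representations of $\Sp_n$ are then irregular on $V_t^{(n)}$, and I do not know how to separate an exterior power from a tensor power. Nor does the method reach the irregular eigenspaces exhibited in \cite[\S5]{bl}, unless they can be built from regular systems.

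\subsection{Abelian surfaces} Lemma \ref{rigid} makes no reference to Hodge numbers. Regularity is needed only to supply the twists, through the lifting theorem in Proposition \ref{link}. For an abelian surface one would need a version of that proposition which allows repeated Hodge--Tate numbers.

\subsection{Bad primes} Theorem \ref{converse} identifies the local components only at almost all places. This is enough for meromorphic continuation and for equidistribution. The functional equation which results has the local factors of the automorphic representations we constructed. I have not proved that these agree with the geometric factors at the remaining places.

\end{document}
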